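\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\T{{\mathbb T}}
\def\m{{\mathfrak m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}
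\title[A strengthening of Watkins's inequality]{A strengthening of Watkins's inequality:\\ Selmer groups, bad primes and the modular degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Watkins conjectured that the $2$-adic valuation of the modular degree $m_E$ of an elliptic curve $E/\Q$ is at least its rank. We prove that $\nu_2(m_E)\geq\dim\Sel_2(E)+\omega(N)-4$, where $\omega(N)$ is the number of bad primes, whenever $E$ has no rational point of order $2$ and some odd prime divides the denominator of $j(E)$ to an odd power. These curves have density one. If $E$ is semistable at $2$ and $E[2]\not\subset E(\Q_2)$, the constant $4$ can be replaced by $1$, which is best possible. For quadratic twists of curves with prime power conductor and a rational point of order $2$, we prove that $\nu_2(m_E)\geq 2\rank E(\Q)+3\omega(N)-5$.
\end{abstract}
\maketitle

\section{Introduction}
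Let $E/\Q$ be an elliptic curve with conductor $N$ and minimal discriminant $\Delta$. It is dominated by $X_0(N)$ over $\Q$ \cite{Wiles,BCDT}, and the least degree of such a map is the \emph{modular degree} $m_E$. We write $\nu_p$ for the $p$-adic valuation and $\omega(N)$ for the number of primes dividing $N$.

\begin{conjecture}[Watkins \cite{Watkins}]\label{conj}
Every elliptic curve $E/\Q$ satisfies $\nu_2(m_E)\geq\rank E(\Q)$.
\end{conjecture}

Curves of odd modular degree are studied in \cite{CE,Yazdani,KK}, and Kazalicki and Slijep\v{c}evi\'c \cite{KS} recently settled the case of prime conductor, rank $2$ and root number $+1$. When $E$ has a rational point of order $2$, descent bounds the rank in terms of $\omega(N)$, and this has given the conjecture in several families \cite{EP,CP,HK}. In particular, Caro \cite{Caro} proved it for all quadratic twists of curves with prime power conductor and a rational point of order $2$. For a class of curves without such a point, Dummigan \cite{Dummigan} used the $2$-Selmer group to deduce the conjecture from a hypothetical $2$-adic isomorphism $R\simeq\T$ of complete intersections. He also showed that the usual Taylor--Wiles method does not apply to it.

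The Atkin--Lehner involutions give another power of $2$ in $m_E$, of size about $2^{\omega(N)}$. Dummigan and Krishnamoorthy \cite{DK} examined how far the various sources of factors of $2$ are independent. We show that, for almost all curves, the contributions of the Selmer group and of the bad primes add up. Put
\[
s(E)=\dim_{\F_2}\Sel_2(E/\Q)-\dim_{\F_2}E(\Q)[2]\geq \rank E(\Q),\qquad t_p=\dim_{\F_2}E(\Q_p)[2],
\]
\[
e(E)=\begin{cases}0&\text{if $4\nmid N$ and $t_2\leq1$,}\\ 1&\text{if $4\nmid N$ and $t_2=2$,}\\ 1+t_2&\text{if $4\mid N$.}\end{cases}
\]

\begin{theorem}\label{main}
Let $E/\Q$ have no rational point of order $2$, and assume that $\nu_{p_0}(j(E))$ is negative and odd for some odd prime $p_0$. Then
\[
\nu_2(m_E)\geq s(E)+\omega(N)-1-e(E)+\sum_{p\parallel N}\max\{\nu_2(\nu_p(\Delta))-1,\,0\}.
\]
In particular, $\nu_2(m_E)\geq s(E)+\omega(N)-4$.
\end{theorem}

The hypotheses are invariant under quadratic twists. They hold for a set of curves of density one, ordered by height: the conditions $\nu_p(j)=-1$ at different primes are independent, and each has density about $1/p$. For these curves the theorem gives Conjecture \ref{conj} as soon as $\omega(N)>e(E)$, and each further bad prime gives a further factor of $2$.

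\begin{corollary}\label{semistable}
Let $E/\Q$ be semistable with no rational point of order $2$. Then
\[
2^{\omega(N)-1}\cdot\#\Sel_2(E/\Q)
\]
divides $m_E$ if $E[2]\not\subset E(\Q_2)$, and it divides $2m_E$ in any case.
\end{corollary}

The exponent $\omega(N)-1$ cannot be raised. The optimal curves with Cremona labels 37a, 57a, 433a, 446d have ranks $1,1,2,2$ and modular degrees $2,4,28,88$ \cite{LMFDB}. The curve 92b, of rank $1$ and modular degree $6$, shows that a correction is needed when $4\mid N$.

For the family of Caro's theorem we obtain larger coefficients, by refining the argument of \cite{EP,Caro}.

\begin{theorem}\label{second}
Let $E$ be a quadratic twist of an elliptic curve with prime power conductor and a rational point of order $2$, and let $N$ be the conductor of $E$. Then
\[
\nu_2(m_E)\geq 2s(E)+3\omega(N)-5\geq\tfrac72\,(s(E)-1).
\]
\end{theorem}

Thus $2\cdot4^{\rank E(\Q)}$ divides $m_E$ for every curve in this family whose own conductor is not a prime power. It is natural to expect that $\nu_2(m_E)\geq s(E)+\omega(N)-C$ holds for \emph{all} $E/\Q$ with an absolute constant $C$. We do not prove this outside the two classes above.

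The proof of Theorem \ref{main} uses no $R\simeq\T$ theorem. We first construct a Hecke module whose congruence number is $m_E$ with the local factors removed. We then bound a Selmer group by this congruence number, using ramified classes at auxiliary primes. That strategy goes back to \cite[Chapter 3]{Wiles}, and Khare and Patrikis \cite{KP} have developed it for $p\geq5$. We obtain a bound without loss through Lemma \ref{minors}, an elementary first-order statement inspired by the congruence modules of Iyengar, Khare and Manning \cite{IKM}. The operators to which we apply it are close to Venkatesh's derived Hecke operators \cite{Venkatesh}. The idea of relating $\Sel_2(E/\Q)$ to the adjoint representation is the one used in \cite{Dummigan}.

\section{Preliminaries}
Let $\rho:G_\Q\to\GL_2(\Z_2)$ be the representation on the Tate module of $E$, and $\bar\rho$ its reduction. We write $G_p\supset I_p$ for decomposition and inertia groups, and $n_p=\nu_p(\Delta)$. Put $u=1$ if $\Delta>0$ and $u=0$ otherwise.

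Under the hypotheses of Theorem \ref{main}, $n_{p_0}$ is odd, so $\bar\rho$ is surjective. A surjective $\bar\rho$ maps $G_{\Q^{\rm ab}}$ onto a group of order $3$. Hence
\begin{equation}\label{noneis}
\text{for every $L$ there are infinitely many primes $\ell\equiv1\pmod L$ with $a_\ell$ odd.}
\end{equation}
Moreover, all curves isogenous to $E$ are then linked to it by isogenies of odd degree. So $u$, $\nu_2(m_E)$ and the numbers $\nu_2(n_p)$ for $p\parallel N$ are constant on the isogeny class.

\subsection{Quadratic twists}
Let $d$ be a fundamental discriminant. Let $E_0$ be semistable at the primes dividing $d$, with good reduction at $2$ if $d$ is even. Put $E=E_0^{(d)}$, and let $f_0,f$ be the corresponding newforms. With $a_p=a_p(E_0)$, define for $p\mid d$
\[
V(p)=\begin{cases}(p-1)(p+1-a_p)(p+1+a_p)&\text{if $p$ is odd and good for $E_0$,}\\ p^2-1&\text{if $p$ is odd and multiplicative for $E_0$,}\\ 2(9-a_2^2)&\text{if $p=2$ and $4\parallel d$,}\\ 8(9-a_2^2)&\text{if $p=2$ and $8\mid d$.}\end{cases}
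\]
By \cite[Theorem 1]{Delaunay}, the Petersson norms satisfy
\begin{equation}\label{pet}
\nu_2\bigl(\|f\|^2/\|f_0\|^2\bigr)=\sum_{p\mid d}\nu_2(V(p)).
\end{equation}
Combining this with \cite[Lemma 3.1]{EP} and the integrality of the Manin constant $c_E$ gives
\begin{equation}\label{twist}
\nu_2(m_E)\geq\nu_2\bigl(m_{E_0}/c_{E_0}^2\bigr)+\sum_{p\mid d}\nu_2(V(p))+\tfrac16\nu_2(\Delta_E/\Delta_{E_0}).
\end{equation}
When $\bar\rho$ is surjective, a version of Ihara's lemma removes the Manin constant.

\begin{lemma}\label{twistlemma}
If $\bar\rho$ is surjective and $d$ is odd, then $\nu_2(m_E)\geq\nu_2(m_{E_0})+\sum_{p\mid d}\nu_2(V(p))$.
\end{lemma}
\begin{proof}
For a cusp form $h$, let $\mathcal L(h)$ be the $\Z_{(2)}$-span of the integrals of $2\pi i\,h(z)\,dz$ between cusps. For $\ell\equiv1$ modulo the level, $T_\ell-\ell-1$ sends such paths to closed cycles. By \eqref{noneis}, $\mathcal L(f)$ and $\mathcal L(f_0)$ are therefore the period lattices tensored with $\Z_{(2)}$. The optimal modular degree is $4\pi^2\|f\|^2$ divided by the covolume of the period lattice. By \eqref{pet}, it suffices to show that $\sqrt d\,\mathcal L(f_0)\subset\mathcal L(f)$.

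Let $h=\sum_{(n,d)=1}a_n(f_0)q^n$. Since $\sqrt d\,h(z)=\sum_{a\bmod d}\chi_d(a)f(z+a/|d|)$, we have $\sqrt d\,\mathcal L(h)\subset\mathcal L(f)$. Let $R_p$ be the operator on modular symbols induced by $z\mapsto pz$. The symbol of $h$ is obtained from that of $f_0$ by applying, for each $p\mid d$, a polynomial in $R_p$ over $\Z_{(2)}$ with constant term $1$. Thus $\mathcal L(h)\subset\mathcal L(f_0)$, and we must prove equality.

If equality fails, some nonzero map $\mathcal L(f_0)\to\F_2$ kills $\mathcal L(h)$. Applying the above polynomials one at a time, we find a nonzero homomorphism $\varphi:\mathrm{Div}^0(\mathbb P^1(\Q))\to\F_2$ which is killed by a nonzero polynomial in some $R_p$, is invariant under some $\Gamma_0(L)$, and satisfies $T_\ell\varphi=a_\ell\varphi$ for $\ell\nmid L$.

The symbols $R_p^k\varphi$ span a finite space and $R_p$ is injective, so $R_p^k\varphi=\varphi$ for some $k\geq1$. Hence $\varphi$ is fixed by $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\Lx&1\end{smallmatrix}\right)$ for all $x\in\Z[1/p]$. These matrices generate a group containing $\Gamma_1(L)$ \cite{Vaserstein}. On the stabilizer of $\varphi$, the map $\gamma\mapsto\varphi([\gamma r]-[r])$ is a homomorphism independent of the cusp $r$. It vanishes on unipotent elements, and hence on $\Gamma_1(L)$. So $\varphi$ factors through the cuspidal divisors of $X_1(L)$, and $T_\ell\varphi=(\ell+1)\varphi$ for $\ell\equiv1\pmod L$. This contradicts \eqref{noneis}.
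\end{proof}

\subsection{Shimura curves}
Let $D$ be a product of an even number of distinct primes of multiplicative reduction. Let $J_D$ be the Jacobian of the Shimura curve $X_0^D(N/D)$, and $\phi_D:J_D\to A_D$ its optimal quotient isogenous to $E$. Define the integer $\delta_D$ by $\phi_D\phi_D^\vee=\delta_D$. The next lemma is a form of the theorem of Ribet and Takahashi \cite{RT,Takahashi}.

\begin{lemma}\label{RTlemma}
If $\bar\rho$ is surjective and $n_{p_0}$ is odd for some $p_0\parallel N$, then
\[
\nu_2(m_E)=\nu_2(\delta_D)+\sum_{p\mid D}\nu_2(n_p).
\]
\end{lemma}
\begin{proof}
When $D$ has an odd number of prime factors, put $\delta_D=\langle g,g\rangle$. Here $g$ is a primitive eigenvector attached to $E$ in the Brandt module of discriminant $D$ and level $N/D$. Let $D*p$ denote $Dp$ if $p\nmid D$, and $D/p$ otherwise.

Suppose that $\omega(D)$ is even and $p\parallel N$. The character group of $J_D$ at $p$, with its monodromy pairing, is a saturated sublattice of the Brandt module for $D*p$. This gives
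\[
\delta_D\,n_p(A_D)=j_p^2\,\delta_{D*p},
\]
where $j_p$ is the order of the cokernel of the map of component groups $\Phi_p(J_D)\to\Phi_p(A_D)$. Moreover, if $p\nmid D$, then $T_\ell=\ell+1$ on $\Phi_p(J_D)$ for $\ell\nmid N$. For these facts see \cite{Ribet,RT,Takahashi}, and \cite[\S6]{Pasten} for levels that are not squarefree.

If $p\nmid D$, the image of $\Phi_p(J_D)$ has odd order by \eqref{noneis}, so
\begin{equation}\label{step}
\nu_2(\delta_D)=\nu_2(\delta_{Dp})+\nu_2(n_p).
\end{equation}
Since $j_{p_0}$ divides the odd number $n_{p_0}(A_D)$, we also have $\nu_2(\delta_D)=\nu_2(\delta_{D*p_0})$. This extends \eqref{step} to the case where $\omega(D)$ is odd. The lemma follows by induction from $\nu_2(\delta_1)=\nu_2(m_E)$.
\end{proof}

\subsection{A Selmer group}\label{selmer}
The three involutions of $\GL_2(\F_2)$, together with $0$, form a subspace of $M_2(\F_2)$. We identify it with $E[2]$ by sending an involution to its nonzero fixed vector. The trace form restricts to the Weil pairing on this subspace. Orthogonal projection is therefore an equivariant map $\mathrm{pr}:\End(E[2])\to E[2]$, and in any basis $e_1,e_2$ it satisfies
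\begin{equation}\label{pr}
\mathrm{pr}\begin{pmatrix}a&b\\c&a\end{pmatrix}=be_1+ce_2.
\end{equation}
At a multiplicative prime, and at $2$ if the reduction is good ordinary, we use a basis in which $\rho|_{G_p}=\left(\begin{smallmatrix}\chi_1&*\\0&\chi_2\end{smallmatrix}\right)$ and the first vector spans the multiplicative part. Thus $e_1$ generates $\mu_2\subset E[2]$, and $\chi_2$ is unramified.

\begin{definition}
Define $L_v\subset H^1(\Q_v,E[2])$ as follows.
\begin{itemize}
\item If $v=\infty$ or $v$ is additive, then $L_v=0$.
\item If $v$ is an odd prime, or $v=2$ and $t_2=2$, then $L_v=H^1_{\rm ur}(\Q_v,E[2])$ for good reduction, and $L_v=e_1H^1_{\rm ur}(\Q_v,\F_2)$ for multiplicative reduction.
\item If $v=2$ and $t_2\leq1$, then $L_v=H^1_{\rm fppf}(\Z_2,E[2])$ for good reduction, and $L_v=e_1H^1(\Q_2,\F_2)$ for multiplicative reduction.
\end{itemize}
Let $\mathcal S(E)\subset H^1(\Q,E[2])$ be the Selmer group defined by the $L_v$.
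\end{definition}

A quadratic twist unramified at a prime $p$ does not change $L_p$.

\begin{lemma}\label{codim}
Let $W_v$ be the Kummer image of $E(\Q_v)$. Put $\iota_p=1$ if $p\parallel N$ and $n_p$ is even, and $\iota_p=0$ otherwise. The codimension of $W_v\cap L_v$ in $W_v$ is at most $u$ at $\infty$, at most $t_p$ at an odd additive prime $p$, at most $\iota_p$ at any other odd prime, and at most $\iota_2+e(E)$ at $2$.
\end{lemma}
\begin{proof}
The dimension of $W_v$ is $u$ at $\infty$, $t_p$ at odd $p$, and $1+t_2$ at $2$. This settles $\infty$ and the additive primes. At a good prime, $W_p=H^1_{\rm fppf}(\Z_p,E[2])$ contains the unramified classes, which form a space of dimension $t_p$. This settles the good primes.

At a multiplicative prime, the points with nonsingular reduction have Kummer image $e_1(\Z_p^\times/\Z_p^{\times2})$, of codimension at most $\iota_p$ in $W_p$. This image lies in $L_p$ unless $p=2$ and $t_2=2$. In that last case $\iota_2=e(E)=1$, and $L_2$ is a line in the three-dimensional space $W_2$.
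\end{proof}

Call a finite $G_2$-module \emph{flat} if it is the generic fibre of a finite flat group scheme over $\Z_2$. Flatness passes to direct sums and subquotients. By Fontaine \cite{Fontaine}, the upper ramification groups $G_2^x$ with $x>1$ act trivially on a flat module killed by $2$.

\begin{lemma}\label{flat}
Let $E$ have good reduction at $2$, and let $y:G_2\to E[2]$ be a cocycle vanishing on $G_2^x$ for all $x>1$. If $E$ is ordinary at $2$ and $t_2\leq1$, assume also that $y$ takes values in $\F_2e_1$. Then $y$ is orthogonal to $L_2$ under the Tate pairing.
\end{lemma}
\begin{proof}
The quadratic characters of $G_2$ that are trivial on $G_2^x$ for $x>1$ are the Kummer classes of units. If $t_2=2$, both coordinates of $y$ are of this kind, so $y$ is orthogonal to the unramified classes. In the other cases $L_2=W_2$ is isotropic, and we show that $y\in W_2$. In the ordinary case, $y\in e_1(\Z_2^\times/\Z_2^{\times2})\subset W_2$.

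In the supersingular case, $F=\Q_2(E[2])$ has Galois group $S_3$ and ramification index $3$ \cite{Serre}. Let $U^i$ be its higher unit groups. By restriction and class field theory, the classes satisfying the ramification bound embed in $\Hom_{S_3}(F^\times/F^{\times2}U^4,E[2])$. The group $F^\times/F^{\times2}U^4$ has a filtration with pieces $\Z/2$, $U^1/U^2$ and $U^3/U^4$. Inertia acts trivially on the first and last pieces, and the middle one has order $4$. So these classes form a space of dimension at most $1$. By Fontaine's bound this space contains the line $W_2$, and hence equals it.
\end{proof}

\section{Lower bounds for a congruence number}\label{sec3}
In this section we assume:
\begin{equation}\label{standing}
E(\Q)[2]=0,\qquad\text{and $p_0\parallel N$ is an odd prime with $n_{p_0}$ odd.}
\end{equation}
Let $D$ be the product of the multiplicative primes other than $p_0$, multiplied by $p_0$ if this is needed to make $\omega(D)$ even. Call a prime \emph{special} if it is odd and of Kodaira type III or III$^*$, and let $\omega_{\rm sp}$ be the number of special primes.

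\subsection{Hecke modules}
Let $\mathcal B$ be the indefinite quaternion algebra of discriminant $D$, let $R$ be an Eichler order of level $N/D$, and put $K_0=\A_f^\times\widehat R^\times\subset\mathcal B_f^\times$. We enlarge $K_0$ to a group $K$ at each prime $p\mid N/p_0$, as follows.
\begin{itemize}
\item If $p$ is not special, we adjoin the Atkin--Lehner element $w_p$.
\item If $p$ is special, then $p^2\parallel N$, so $R_p^\times$ is conjugate to the group of matrices in $\GL_2(\Z_p)$ that are diagonal modulo $p$. We adjoin the corresponding conjugate of $\GL_2(\Z_p)$.
\end{itemize}
For a prime $q\nmid2N$, let $K(q)\subset K$ be the subgroup of $\Gamma_0(q)$-level at $q$.

Let $U$ be one of $K_0$, $K$, $K(q)$, and let $\sigma_\infty$ be complex conjugation on $\mathbb C\setminus\mathbb R$. A \emph{coefficient module} is a finitely generated $\Z_2$-module $\Sigma$ on which $U\times\langle\sigma_\infty\rangle$ acts through a finite quotient, with $\Q^\times$ and the groups $R_p^\times$ at primes outside the level acting trivially. We write $H^i(U,\Sigma)$ for the cohomology of the associated local system on the orbifold
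\[
(\mathcal B^\times/\Q^\times)\backslash\bigl((\mathbb C\setminus\mathbb R)\times\mathcal B_f^\times/U\bigr)/\langle\sigma_\infty\rangle .
\]
By strong approximation, this is the cohomology of a discrete subgroup of $\PGL_2(\mathbb R)$.

Let $P$ be the polynomial ring over $\Z_2$ in the Hecke operators $T_p$ and the central operators $S_p$, for $p\nmid N$. We omit finitely many odd primes, such as $q$, when necessary. Define $\lambda:P\to\Z_2$ by $\lambda(T_p)=a_p$ and $\lambda(S_p)=1$. Put $\m=(2,\ker\lambda)$ and $M(U,\Sigma)=H^1(U,\Sigma)_\m$.

\begin{lemma}\label{exact}
We have $H^i(U,\Sigma)_\m=0$ for $i\neq1$. Hence $M(U,-)$ is exact and takes lattices to lattices.
\end{lemma}
\begin{proof}
By d\'evissage and Nakayama's lemma we may assume that $2\Sigma=0$. Call a Hecke module over $\F_2$ Eisenstein if $T_\ell$ is nilpotent on it for all primes $\ell\equiv1$ modulo some integer. By \eqref{noneis}, such a module vanishes at $\m$.

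Shrinking $U$ at primes of the level, choose a normal open subgroup $U'\supset\Q^\times$ which acts trivially on $\Sigma$ and whose Shimura curve $X'$ has no elliptic points. The groups $H^0(X',\F_2)$ and $H^2(X',\F_2)$ are Eisenstein. With $G=(U/U')\times\langle\sigma_\infty\rangle$, the Hochschild--Serre spectral sequence gives
\[
H^i(U,\Sigma)_\m=H^{i-1}\bigl(G,\,H^1(X',\F_2)_\m\otimes\Sigma\bigr).
\]
This vanishes for $i=0$. By dimension shifting, it remains to prove vanishing for $i\geq3$ and every finite $\F_2[G]$-module $\Sigma$.

An involution in our discrete group is represented by an element $\gamma\in\mathcal B^\times$ of trace $0$, whose norm has even valuation at all primes not dividing $N/p_0$. So $\Q[\gamma]$ is either $\Q\times\Q$ or one of finitely many quadratic fields unramified at $p_0$. None of these fields is $\Q(\sqrt\Delta)$, the only quadratic subfield of $\Q(E[2])$. For each of them we can therefore choose a large inert prime $\ell$ with $a_\ell$ odd. Let $U''\subset U$ have $\Gamma_0(\ell)$-level at these primes. The operator $\prod T_\ell$ is invertible on $H^i(U,\Sigma)_\m$ and factors through $H^i(U'',\Sigma)$. It thus suffices to show that the latter group is Eisenstein for $i\geq3$.

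In the discrete group $\Gamma$ attached to $U''$, every involution has $\Q[\gamma]=\Q\times\Q$. If $D>1$, then $\Gamma$ has no $2$-torsion, and $H^i(\Gamma,\Sigma)=0$ for $i\geq3$. If $D=1$, every involution is a reflection in a geodesic joining two cusps. Its centralizer has order $2$, since $\Gamma$ contains no rotation of order $2$. By \cite[Corollary X.7.4]{Brown}, restriction to the subgroups of order $2$ is injective on $H^i(\Gamma,\Sigma)$ for $i\geq3$. Each such subgroup fixes a cusp, so $H^i(\Gamma,\Sigma)$ embeds in the cohomology of the Borel--Serre boundary. The boundary cohomology is Eisenstein at torsion-free level, and hence at level $U''$ by Hochschild--Serre.
\end{proof}

If $\Sigma$ is a lattice on which $\sigma_\infty$ acts trivially, then
\begin{equation}\label{aut}
M(U,\Sigma)\otimes\overline\Q_2=\bigoplus_\pi(\pi_f\otimes\Sigma)^U .
\end{equation}
Here $\pi$ runs, with multiplicity one, over the cuspidal representations of $\mathcal B^\times$ of weight $2$ whose eigenvalues are congruent to $\lambda$. By Chebotarev's theorem, omitting finitely many odd primes from $P$ does not change this module.

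\subsection{Removing the local factors}
The factors at the real place and at the Atkin--Lehner involutions appear in \cite{CE,DK}. We need to remove them simultaneously, while keeping a Hecke module that can be deformed.

\begin{proposition}\label{local}
There is a lattice $\Sigma$ for $K$, on which $\A_f^\times$ and $\sigma_\infty$ act trivially and the adjoined elements $w_p$ act by signs, with the following property. The $\lambda$-eigenspace of $M=M(K,\Sigma)$ has rank one, and there are $\lambda$-eigenvectors $v\in M$ and $v^*\in\Hom(M,\Z_2)$ such that $\eta=v^*(v)$ is a power of $2$ with
\begin{equation}\label{eta}
\nu_2(\eta)=\nu_2(\delta_D)-u-(\omega(N)-1)-\omega_{\rm sp}.
\end{equation}
\end{proposition}
\begin{proof}
Let $H=H^1(J_D(\mathbb C),\Z_2)_\m=M(K_0,\Z_2[\sigma_\infty])$. The involution $\sigma_\infty$ is the complex conjugation of the canonical model \cite{Shimura}. By Lemma \ref{exact},
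\[
M(K_0,\Z_2)=H^{\sigma_\infty}=(1+\sigma_\infty)H.
\]
Let $x$ generate $H^1(A_D(\mathbb C),\Z_2)^{\sigma_\infty}$. Then $(1+\sigma_\infty)H^1(A_D(\mathbb C),\Z_2)=2^u\Z_2x$. So $v_0=\phi_D^*x$ is an eigenvector of $M(K_0,\Z_2)$, and $v_0^*=2^{-u}(\phi_D^\vee)^*$ is an eigenfunctional on it with values in $\Z_2x\simeq\Z_2$. They satisfy $v_0^*(v_0)=2^{-u}\delta_D$.

By Shapiro's lemma, $M(K_0,\Z_2)=M(K,\Sigma_0)$, where $\Sigma_0=\Z_2[K/K_0]=\bigotimes_{p\mid N/p_0}\Sigma_{0,p}$. The $\lambda$-eigenspace has rank one. By \eqref{aut}, exactly one irreducible constituent $\tau_p$ of $\Sigma_{0,p}\otimes\overline\Q_2$ contributes to it. This constituent has multiplicity one and is defined over $\Q_2$. Let $\mathbf e_p$ be the projector onto it, and put
\[
\Sigma_p^+=\mathbf e_p\Sigma_{0,p},\qquad\Sigma_p^-=\Sigma_{0,p}\cap\Sigma_p^+,\qquad\Sigma^\pm=\bigotimes_p\Sigma_p^\pm.
\]
By exactness, $M(K,\Sigma^-)$ is saturated in $M(K,\Sigma_0)$, so it contains $v_0$. Also $M(K,\Sigma_0)$ projects onto $M(K,\Sigma^+)$, so $v_0^*$ is integral on $M(K,\Sigma^+)$. We claim that
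\begin{equation}\label{div}
M(K,\Sigma^-)\subset2^{\omega(N)-1+\omega_{\rm sp}}M(K,\Sigma^+).
\end{equation}
Granting this, take $\Sigma=\Sigma^+$, divide $v_0$ by this power of $2$, and rescale $v_0^*$ by a unit.

We prove \eqref{div} by replacing $\Sigma_p^-$ with $\Sigma_p^+$ one prime at a time. If $p$ is not special, $\Sigma_{0,p}$ is the group ring of a group of order $2$, and $\Sigma_p^-=2\Sigma_p^+$.

At a special prime $p$ we must gain a factor $4$. Here $\Sigma_{0,p}=\Z_2[\PGL_2(\F_p)/T]$, with $T$ the diagonal torus. Inertia at $p$ acts on the Tate module through a cyclic group of order $4$. So $\tau_p$ is a principal series of dimension $p+1$ if $p\equiv1\pmod4$, and is cuspidal of dimension $p-1$ if $p\equiv3\pmod4$. In neither case does it have a nonzero vector fixed by a Borel subgroup.

Extend scalars to $\Z_2[\mu_p]$, and let $\mathbf e_\theta$ be the idempotent of a character $\theta$ of the upper unipotent group. The coefficient of the coset $[T]$ in $\mathbf e_p[T]$ is $\dim\tau_p/(p(p+1))$, as one sees by taking the trace of $\mathbf e_p$. For $\theta=1$ the vector $\mathbf e_\theta\mathbf e_p[T]$ is fixed by the Borel subgroup, so it is zero. The $p-1$ nontrivial characters are permuted transitively by $T$. For $\theta\neq1$, the coefficient of $[T]$ in $\mathbf e_\theta\mathbf e_p[T]$ is therefore
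\[
\frac{\dim\tau_p}{p(p^2-1)},
\]
which has $2$-adic valuation at most $-2$. Since $\mathbf e_\theta\tau_p$ is a line, it follows that $\mathbf e_\theta\Sigma_p^-\subset4\Sigma_p^+$.

Hence the unipotent group, and so all of $\SL_2(\F_p)$, acts trivially on $Q=(\Sigma_p^-+4\Sigma_p^+)/4\Sigma_p^+$. All composition factors of $Q$ are thus trivial. Let $\Sigma'$ be the tensor product of the lattices at the other primes. Then $M(K,\Sigma')=0$ by \eqref{aut}, because a contributing $\pi$ would be unramified at $p$, while $\bar\rho$ is ramified there ($n_p$ is odd). By exactness $M(K,Q\otimes\Sigma')=0$. This gives $M(K,\Sigma_p^-\otimes\Sigma')\subset4M(K,\Sigma_p^+\otimes\Sigma')$, and \eqref{div} follows.
\end{proof}

We fix $\Sigma,M,v,v^*,\eta$ from now on. Since $P$ acts semisimply on $M\otimes\Q_2$, we can also fix $x_0\in P$ such that
\begin{equation}\label{x0}
\kappa:=\lambda(x_0)\neq0,\qquad \eta\,x_0m=\kappa\,v^*(m)\,v\quad\text{for all }m\in M.
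\end{equation}
The finitely many primes occurring in $x_0$ will never be omitted from $P$.

\subsection{Derivations}
Let $\Lambda=\Z/2^n\Z$. A \emph{derivation} is a $\Z_2$-linear map $B:P\to\End(M/2^nM)$ such that $B(xy)=xB(y)+B(x)y$. We attach to it the function $b(x)=v^*B(x)v\in\Lambda$.

\begin{lemma}\label{minors}
Let $B_1,\dots,B_g$ be derivations, and suppose that $n>g\,\nu_2(\kappa\eta)$. Then $b_1,\dots,b_g$ generate a subgroup of order at most $\eta$ in $\Hom(P,\Z/\eta\Z)$.
\end{lemma}
\begin{proof}
Take $k$ of the derivations, say $B_1,\dots,B_k$, and elements $x_1,\dots,x_k\in\ker\lambda$. We work in the tensor product of $\End(M/2^nM)$ with the exterior algebra on $\theta_1,\dots,\theta_k$, and put
\[
\mathbf x=\sum_ix_i\theta_i,\qquad\mathbf B_j=\sum_iB_j(x_i)\theta_i.
\]
Then $v^*\mathbf x=0$, $\mathbf xv=0$ and $x_0\mathbf x=\mathbf xx_0$. The identity $B_j(xy)=B_j(yx)$ gives
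\[
\mathbf x\mathbf B_j=-\mathbf B_j\mathbf x,\qquad x_0\mathbf B_j-\mathbf B_jx_0=\mathbf xB_j(x_0)-B_j(x_0)\mathbf x.
\]
Consider an expression $v^*Yv$, where $Y$ is a product of factors $\mathbf B_j$ and $x_0$. Moving $x_0$ past a factor $\mathbf B_j$ does not change its value. Indeed, in each of the two error terms $\mathbf x$ can be moved outwards until it meets $v^*$ or $v$. Using \eqref{x0}, we obtain
\begin{align*}
(\kappa\eta)^{k-1}\,v^*\mathbf B_1\cdots\mathbf B_kv&=v^*\mathbf B_1(\eta x_0)\mathbf B_2\cdots(\eta x_0)\mathbf B_kv\\
&=\kappa^{k-1}\prod_{j=1}^kv^*\mathbf B_jv=\kappa^{k-1}\det(b_j(x_i))\,\theta_1\cdots\theta_k.
\end{align*}
Thus every integer lift of $\det(b_j(x_i))$ is divisible by $\eta^{k-1}$.

Since $b_j(1)=0$, our subgroup is detected by finitely many $x_i\in\ker\lambda$. Lift the matrix $(b_j(x_i))$ to $\Z_2$, and let $d_1,\dots,d_k$ be those of its elementary divisors that properly divide $\eta$. The subgroup has order $\eta^k/(d_1\cdots d_k)$. If $k\geq1$, then $d_1\cdots d_k$ is the greatest common divisor of the $k\times k$ minors, so it is divisible by $\eta^{k-1}$.
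\end{proof}

\subsection{Auxiliary primes}
Write $\Lambda[\eps]$ for the dual numbers over $\Lambda$. We use two theorems of Carayol \cite{Carayol94} on residually absolutely irreducible representations over complete local rings with finite residue field. Such a representation is determined up to conjugacy by its traces, and it can be defined over the ring generated by its traces.

\begin{proposition}\label{aux}
Let $q\nmid N$ be a prime such that $q\equiv1\pmod{2^{n+2}}$, every prime dividing $N/p_0$ is a square modulo $q$, and $\bar\rho(\Frob_q)$ has order $2$. Then there are a derivation $B$ and a representation $\tilde\rho=(1+\eps z)\rho:G_\Q\to\GL_2(\Lambda[\eps])$, unramified outside $2Nq$, with the following properties.
\begin{itemize}
\item[(a)] We have $\tr\tilde\rho(\Frob_p)=a_p+\eps b(T_p)$ for almost all $p$, and $\tr z$ takes values in $2\eta\Lambda$.
\item[(b)] For some $\sigma\in I_q$ we have $(a_q^2-4)\bigl(z(\sigma)-\eta\rho(\Frob_q)^{-1}\bigr)=0$.
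\item[(c)] If $N$ is odd, then $\tilde\rho|_{G_2}$ is flat.
\item[(d)] Suppose that $E$ is good ordinary or multiplicative at $2$. There are characters $\tilde\chi_i=\chi_i+\eps\chi_i'$ of $G_2$, with $\tilde\chi_2$ unramified and $\tilde\chi_1\tilde\chi_2=\det\tilde\rho$, such that
\begin{equation}\label{ord}
(\tilde\rho(g)-\tilde\chi_1(g))(\tilde\rho(h)-\tilde\chi_2(h))=0\qquad(g,h\in G_2).
\end{equation}
In the multiplicative case, $\chi_2'(\Frob_2)\in\eta\Lambda$. In the good case, with $\alpha=\chi_2(\Frob_2)$, we have $(2\alpha-a_2)\chi_2'(\Frob_2)=\alpha b(T_2)-2b(S_2)$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{The derivation.} Choose a surjective character $\tau:\A_f^\times/\Q^\times\to\Z/2^{n+1}\Z$ of conductor $q$. Write $k\in K(q)$ as $k_qk^q$, according to its components at $q$ and away from $q$, and let $d(k_q)$ be the lower right entry of $k_q$. The hypothesis on squares says that $\tau(\Nrd k^q)$ is even. So
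\[
\psi(k)=\tau(d(k_q))+\tfrac12\tau(\Nrd k^q)
\]
defines a homomorphism from $K(q)$ to the group $C=\Z/2^n\Z$. It agrees with $\tau$ modulo $2^n$ on the centre, so it is trivial on $\Q^\times$. Let $K(q)$ act on the group ring $\Z_2[C]$ through $\psi$, and put
\[
\widehat M=M(K(q),\Sigma\otimes\Z_2[C]),\qquad M_q=M(K(q),\Sigma).
\]
The operator $U_q$ acts compatibly on both modules.

By Lemma \ref{exact}, the surjection $\Z_2[C]\to\Lambda[\eps]$, $[i]\mapsto1+i\eps$, gives a quotient $\widetilde M$ of $\widehat M$ and an exact sequence of $P$-modules
\[
0\longrightarrow M_q/2^n\xrightarrow{\ \eps\ }\widetilde M\longrightarrow M_q/2^n\longrightarrow0.
\]
Choose a $\Lambda$-linear splitting. Then $x\in P$ acts on $\widetilde M$ as $x+\eps B'(x)$, where $B'$ satisfies the Leibniz rule.

Let $i,i':M\to M_q$ be the two degeneracy maps, with $i$ the restriction. Let $i'_*:M_q\to M$ be the transfer corresponding to $i'$. The standard relations are
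\[
U_qi=iT_q-i',\qquad i'_*i=T_q,\qquad i'_*i'=q+1.
\]
We define the derivation $B(x)=i'_*B'(x)i$.

\emph{The representation.} Let $\T$ be the image of $P$ in $\End(\widehat M)$. It is local, and it is reduced by \eqref{aut}. It contains the image of $C$, which is generated by the $S_p$. The Galois representations of the $\pi$ in \eqref{aut} give $\rho_\T:G_\Q\to\GL_2(\T)$, with characteristic polynomial $X^2-T_pX+pS_p$ at $\Frob_p$. Its determinant is the cyclotomic character times a $C$-valued character of conductor $q$. The map $\lambda+\eps b$ is a ring homomorphism $\T\to\Lambda[\eps]$. Composing $\rho_\T$ with it, and conjugating, gives $\tilde\rho$. Since
\begin{equation}\label{diamond}
b([1])=v^*i'_*iv=a_q\eta
\end{equation}
and $a_q$ is even, (a) holds.

\emph{The prime $q$.} Choose $\sigma\in I_q$ with $\det\rho_\T(\sigma)=[1]$, and a Frobenius element $\varphi\in G_q$. We claim that on $\widehat M$
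\begin{equation}\label{Uq}
\det\rho_\T(\sigma)\,\tr\rho_\T(\sigma^{-1}\varphi)-\tr\rho_\T(\varphi)=([1]-1)\,U_q.
\end{equation}
This can be checked on each $\pi$, by local-global compatibility \cite{Carayol86}. If $C$ acts trivially, then inertia at $q$ is unipotent and both sides vanish. Otherwise $\pi_q$ is a principal series of conductor $q$. The restriction to $G_q$ is then a sum of two characters, one of which is unramified and sends $\varphi$ to $U_q$. This gives \eqref{Uq}.

Put $X=z(\sigma)$ and $F=\rho(\varphi)$, and let $X^\dagger=\tr X-X$ be the adjugate of $X$. The right side of \eqref{Uq} acts on $\widetilde M$ as $\eps U_q$. From \eqref{diamond} and \eqref{Uq} we get, in $\Lambda$,
\[
\tr X^\dagger=a_q\eta=\eta\tr F,\qquad\tr(X^\dagger F)=v^*i'_*U_qiv=(a_q^2-q-1)\eta=\eta\tr F^2.
\]
The tame relation gives $FXF^{-1}=qX=X$. As $F$ is not scalar modulo $2$, both $X$ and $X^\dagger$ lie in $\Lambda+\Lambda F$. The trace form on this ring has discriminant $a_q^2-4$, so $(a_q^2-4)(X^\dagger-\eta F)=0$. Taking adjugates gives (b).

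\emph{The prime $2$.} If $N$ is odd, each $\pi$ is unramified at $2$, and its Galois representation comes from an abelian variety with good reduction at $2$. This gives (c).

In the situation of (d), the representation of $G_2$ attached to each $\pi$ is upper triangular with an unramified quotient. If $N$ is odd, Frobenius acts on this quotient by the unit root in $\T$ of $X^2-T_2X+2S_2$. If $2\parallel N$, then $2\mid D$, and Frobenius acts by the eigenvalue of $w_2$. By the construction of $\widehat M$, this eigenvalue is given by $\pm[k]$, for a sign and an element $k\in C$ independent of $\pi$. In both cases the two diagonal characters take values in $\T$, and \eqref{ord} holds over the reduced ring $\T$. Applying $\lambda+\eps b$ and using \eqref{diamond} gives (d).
\end{proof}

\section{The Main Result}

\begin{proposition}\label{key}
If $E$ satisfies \eqref{standing}, then
\[
\nu_2(m_E)\geq\dim\mathcal S(E)+u+\omega(N)-1+\omega_{\rm sp}+\sum_{p\parallel N}\nu_2(n_p).
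\]
\end{proposition}
\begin{proof}
Let $\xi_1,\dots,\xi_r$ be cocycles representing a basis of $\mathcal S(E)$. By \eqref{eta} and Lemma \ref{RTlemma}, we have to show that $2^r\leq\eta$. Suppose that $2^r>\eta$.

\emph{Step 1: choice of primes.} Let $F$ be the field generated by $E[2]$, $\mu_{2^\infty}$ and the $\sqrt p$ for $p\mid N$. The commutator subgroup of $\mathrm{Gal}(F/\Q)$ has order $3$ and has no nonzero invariants on $E[2]$. So $H^1(\mathrm{Gal}(F/\Q),E[2])=0$, and the $\xi_i$ remain independent on $G_F$. As $E[2]$ is absolutely irreducible, the map $(\xi_i):G_F\to E[2]^r$ is surjective.

Choose an element of $G_\Q$ that moves $\sqrt{p_0}$ and fixes $\mu_{2^\infty}$ and the other $\sqrt p$. It moves $\sqrt\Delta$, so it acts on $E[2]$ with order $2$. Multiplying it by suitable elements of $G_F$, we obtain $\gamma_1,\dots,\gamma_r$ such that
\begin{equation}\label{dual}
\xi_i(\gamma_j)\notin(\gamma_j-1)E[2]\quad\text{if and only if}\quad i=j.
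\end{equation}
The curve $E$ has no complex multiplication, so by \cite{Serre} the image under $\rho$ of the common kernel of the $\xi_i$ in $G_F$ is open in $\SL_2(\Z_2)$. We may therefore also arrange that $\tr\rho(\gamma_j)\neq\pm2$.

Fix $n$ large in terms of $r$, $\kappa$, $\eta$, $N$ and the $\gamma_j$. By Chebotarev's theorem, choose distinct large primes $q_j$ whose Frobenius elements agree with $\gamma_j$ on $E[2^{n+2}]$, on the $\sqrt p$ for $p\mid N$, and under all the $\xi_i$. These primes satisfy the hypotheses of Proposition \ref{aux}, and $\nu_2(a_{q_j}^2-4)$ is independent of $n$. Omit them from $P$, and let $B_j$, $b_j$, $z_j$ be given by that proposition.

\emph{Step 2: division by $\eta$.} Since $2^r>\eta$, Lemma \ref{minors} provides integers $\beta_j$, not all even, with $\sum\beta_jb_j\equiv0\pmod\eta$. Put $z=\sum\beta_jz_j$. By (a), the representations $(1+\eps z)\rho$ and $\rho$ have the same traces modulo $\eta$. By Carayol's theorem, $z$ is a coboundary modulo $\eta$. After subtracting a coboundary we may write
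\[
z=\eta c,
\]
where $c$ is a cocycle for the adjoint action with values in $M_2(\Z/2^{n'}\Z)$, and $n'=n-\nu_2(\eta)$. Let $\bar c$ be its reduction modulo $2$. By (a) we have $\tr\bar c=0$. By \eqref{pr}, the cocycle $y=\mathrm{pr}(\bar c)$ is given in any basis by
\[
y=\bar c_{12}e_1+\bar c_{21}e_2 .
\]
By (b), and because $n$ is large, there is $\sigma_j\in I_{q_j}$ with $\bar c(\sigma_j)=\beta_j\bar\rho(\gamma_j)$. Hence $y$ is ramified at $q_j$ whenever $\beta_j$ is odd.

\emph{Step 3: $y$ is orthogonal to $L_v$ for all $v\notin\{q_1,\dots,q_r\}$.} There is nothing to prove at $\infty$ or at additive primes. At odd good primes $y$ is unramified.

Let $p$ be an odd multiplicative prime. In the basis of Section \ref{selmer}, $c_{21}$ is a cocycle of $G_p$ for the inverse of the cyclotomic character. By the tame relation, its restriction to $I_p$ is killed by $p^2-1$. As $n'$ is large, $\bar c_{21}$ is unramified. Hence $y$ is orthogonal to $L_p=e_1H^1_{\rm ur}(\Q_p,\F_2)$.

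Suppose next that $E$ is good ordinary or multiplicative at $2$. The $\eps$-part of \eqref{ord} is linear in $(z,\chi_1',\chi_2')$, and it holds for coboundaries with $\chi_1'=\chi_2'=0$. So it holds for $\eta c$, with the corresponding linear combinations $\chi_1',\chi_2'$. By (d) and the congruence $\sum\beta_jb_j\equiv0$, the function $\chi_2'$ is divisible by $\eta$. So is $\chi_1'$, because $\chi_1'/\chi_1+\chi_2'/\chi_2=\tr z$. We may therefore divide the identity by $\eta$. Its $(1,1)$ and $(2,1)$ entries then give, for $g,h\in G_2$,
\begin{align}
\rho_{12}(g)\,c_{21}(h)&\equiv0\pmod2,\label{e11}\\
(c_{21}\chi_1)(g)\,(\chi_1-\chi_2)(h)&\equiv(c_{21}\chi_1)(h)\,(\chi_1-\chi_2)(g)\pmod{2^{n'}}.\label{e21}
\end{align}
If $t_2\leq1$, some $\rho_{12}(g)$ is odd, and \eqref{e11} shows that $y|_{G_2}$ takes values in $\F_2e_1$. If $t_2=2$, take $h\in I_2$ with cyclotomic character $-1$ in \eqref{e21}. Since $\chi_1/\chi_2$ is cyclotomic modulo $4$, we find that $\bar c_{21}|_{G_2}$ is a multiple of the character of $\Q_2(i)$. That character is orthogonal to the unramified one. This proves the assertion when $2\parallel N$.

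Finally, suppose that $N$ is odd. Flat extension classes form a group, so by (c) the module $\Lambda[\eps]^2$ with the action $(1+\eps\eta c)\rho$ is flat. It has the submodule $\Lambda^2\oplus\eps\eta\Lambda^2$, whose reduction modulo $2$ is $(1+\eps\bar c)\bar\rho$. By Fontaine's bound, $\bar c$ vanishes on $G_2^x$ for $x>1$. Together with the preceding paragraph, this verifies the hypotheses of Lemma \ref{flat}. So $y$ is orthogonal to $L_2$.

\emph{Step 4: reciprocity.} Choose $i$ with $\beta_i$ odd. The local invariants of $y\cup\xi_i$ sum to zero. They vanish away from the $q_j$ by Step 3. They vanish at $q_j$ for $j\neq i$, since $\xi_i$ is locally trivial there by \eqref{dual}. At $q_i$, the class $\xi_i$ spans the one-dimensional space of unramified classes, which is its own annihilator, and $y$ is ramified. So the invariant at $q_i$ is nonzero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
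Let $d\equiv1\pmod4$ be, up to sign, the product of the odd primes at which $E$ has type I$_k^*$ for some $k\geq0$. Put $E_0=E^{(d)}$, with conductor $N_0$. Then $E_0$ is semistable at the primes dividing $d$, and has the same Kodaira type as $E$ at all other primes. In particular $E_0$ satisfies \eqref{standing}. Proposition \ref{key} and Lemma \ref{twistlemma} give
\[
\nu_2(m_E)\geq\dim\mathcal S(E_0)+u+\omega(N_0)-1+\omega_{\rm sp}+\sum_{p\parallel N}\nu_2(n_p)+\sum_{p\mid d}\nu_2(V(p)).
\]
At an odd additive prime, $E(\Q_p)[2]$ embeds in the component group. So $t_p\leq1$ at special primes, and $t_p=0$ at odd primes of type II, IV, IV$^*$ or II$^*$. Identify $E[2]$ with $E_0[2]$. Lemma \ref{codim} away from $d$, and the equality $\dim W_p=t_p$ at $p\mid d$, give
\[
\dim\mathcal S(E_0)\geq s(E)-u-e(E)-\omega_{\rm sp}-\sum_{p\parallel N}\iota_p-\sum_{p\mid d}t_p.
\]
For $p\mid d$ we have $\nu_2(V(p))\geq1+t_p$. Indeed, $2^{t_p}$ divides $\#E_0(\F_p)$ in the good case, and $8\mid p^2-1$ in the multiplicative case. Finally, $\omega(N)\leq\omega(N_0)+\omega(d)$ and $\nu_2(n_p)-\iota_p=\max\{\nu_2(n_p)-1,0\}$. The theorem follows.
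\end{proof}

\begin{proof}[Proof of Corollary \ref{semistable}]
If $n_p$ were even for every odd $p\mid N$, then $\Q(E[2])$ would contain a cubic field unramified at all odd primes. No such field exists. So Theorem \ref{main} applies, with $e(E)=0$ if $E[2]\not\subset E(\Q_2)$ and $e(E)=1$ otherwise.
\end{proof}

\section{Twists of curves with prime power conductor}
The idea here is that a twisting prime which is able to enlarge the Selmer group must make $V(q)$ more divisible by $2$.

Let $E_0$ have a rational point of order $2$. Start from a minimal model, pass to $y^2=x^3+b_2x^2+8b_4x+16b_6$, and translate $x$ by an integer root of the cubic. This gives an integral model
\[
E_0:\ y^2=x(x^2+ax+b),
\]
with $a^2-3b=c_4(E_0)$ and discriminant $2^{12}\Delta_{E_0}$. Let $d$ be a fundamental discriminant or $1$, let $d_0$ be its squarefree part, and let $E=E_0^{(d)}$ be the curve $y^2=x(x^2+ad_0x+bd_0^2)$, of conductor $N$.

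The Selmer groups of the $2$-isogeny with kernel $\langle(0,0)\rangle$ and of its dual are subgroups of $\Q^\times/\Q^{\times2}$. They are supported on the primes dividing $(a^2-4b)d_0$ and $bd_0$, respectively \cite[X.4]{Silverman}. For a prime $q$, let $k_q\in\{0,1,2\}$ be the number of these two groups that contain a class of odd valuation at $q$.

If $q\nmid N$, including the case $q=2$, then $k_q=0$, because the local classes come from torsors under a group scheme of order $2$ over $\Z_q$. Inspection of the real points shows that at most one of the two groups contains a negative class. The exact sequence relating them to $\Sel_2(E/\Q)$ shows that $s(E)$ is at most the sum of their dimensions minus $2$. Hence
\begin{equation}\label{descent}
s(E)\leq\sum_{q\mid N}k_q-1\leq2\omega(N)-1.
\end{equation}

\begin{lemma}\label{gain}
Assume that \eqref{twist} applies, and let $q\mid d$ be a prime of good reduction for $E_0$. Then $q$ contributes at least $3+2k_q$ to the right side of \eqref{twist}, where the discriminant term is counted with $q=2$.
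\end{lemma}
\begin{proof}
Let $q$ be odd. If a point of $E(\Q_q)$ has $\nu_q(x)$ odd, then the equation forces $\nu_q(x)=1$, and $x/d_0$ is a root of $X^2+aX+b$ modulo $q$. So $a^2-4b$ is a square modulo $q$. The same argument applies to the isogenous curve, with $16b$ in place of $a^2-4b$. Thus $k_q$ is at most the number of squares modulo $q$ among $a^2-4b$ and $b$.

The numbers $q+1\mp a_q$ count the points on the reduction of $E_0$ and on its quadratic twist. Both are even, so $\nu_2(V(q))\geq3$. If $k_q\geq1$, then $E_0$ or its $2$-isogenous curve has full $2$-torsion over $\F_q$. Both numbers are then divisible by $4$, so $\nu_2(V(q))\geq5$.

If $k_q=2$, the roots $x_1,x_2$ of $X^2+aX+b$ lie in $\F_q$, and their product is a square. On one of the two twists, $-x_1$ and $-x_2$ become squares, so $(0,0)$ is divisible by $2$. One of the two numbers is therefore divisible by $8$. Their sum is $2(q+1)$, so both are divisible by $8$ if $q\equiv3\pmod4$. If instead $q\equiv1\pmod4$, then $4\mid q-1$. In either case $\nu_2(V(q))\geq7$.

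Let $q=2$. The curve $E_0$ is ordinary at $2$, since it has a rational point of order $2$. So $a_2$ and $c_4(E_0)$ are odd. The ratio $\Delta_E/\Delta_{E_0}$ is a sixth power of positive $2$-adic valuation, so the discriminant term is at least $1$. The contribution is thus at least $7$ if $8\mid d$, and at least $5$ if $4\parallel d$. In the latter case $d_0$ is odd, and one of $b$, $a^2-4b$ is odd because $a^2-3b$ is. Hence $k_2\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Write $E=E_0^{(d)}$, where the conductor $N_0$ of $E_0$ is a power of $p$, and put $\mu=\nu_2(m_{E_0}/c_{E_0}^2)$. We use the classification of Setzer and Mulholland, recalled in \cite[Section 2.2]{Caro}. After absorbing a twist ramified only at $p$ into $E_0$, we are in one of two cases.
\begin{itemize}
\item[(i)] $N_0=p$ is an odd prime. Then $\mu\geq-2$ by \cite[Sections 2.2 and 3.3]{Caro}.
\item[(ii)] $N_0\in\{32,49,64,128,256\}$ and $p\nmid d$. Then the tables \cite{LMFDB} give $\mu\geq0$, except that $\mu=-1$ for $y^2=x^3-x$.
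\end{itemize}
Put $\gamma=3$ if $p\mid d$, and $\gamma=0$ otherwise. The prime $p$ contributes at least $\gamma$ to \eqref{twist}, and the discriminant term vanishes when $d$ is odd. By Lemma \ref{gain} and \eqref{descent},
\[
\nu_2(m_E)\geq\mu+\gamma+\sum_{q\mid N,\ q\neq p}(3+2k_q)\geq2s(E)+3\omega(N)-1+(\mu+\gamma-2k_p).
\]
It remains to check that $\mu+\gamma-2k_p\geq-4$. Since $k_p\leq2$, this is clear when $\mu+\gamma\geq0$. Otherwise $\mu\geq-2$, and it suffices to show that $k_p\leq1$. In case (i) we then have $p\nmid d$ and $p\nmid a^2-3b$, so $p$ does not divide both $b$ and $a^2-4b$. In case (ii), $E$ is $y^2=x^3-d^2x$ with $d$ odd, and one of the two Selmer groups is supported on $d$. This proves the first inequality of the theorem. The second follows from \eqref{descent}.
\end{proof}

\end{document}
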